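\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\ON}{\mathsf{ON}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}
\title{\textbf{The Optimal Prophet Inequality for Combinatorial Auctions\\ with $L$-local Valuations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Online Combinatorial Auctions (OCA) in which every realized valuation depends on at most $L$ items. This class contains Network Revenue Management (NRM) with $L$-bounded products, as well as the prophet inequality for $L$ partition matroids. Against the fluid LP, the familiar guarantee of $1/(1+L)$ cannot be improved when $L$ is a prime power. We ask what is possible against the prophet, who sees all arrivals in advance.

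We determine the answer up to an absolute constant: the optimal guarantee is
\[\Theta\!\left(\frac{\log L}{L\log\log L}\right).\]
If all positive values lie within a factor $\Delta$ of each other, it is $\Theta\big(\log L/(L\log(2\min\{\Delta,\log L\}))\big)$.

The positive result allows arbitrary inventories and improves on $1/(1+L)$ by an unbounded factor. The matching impossibility result goes below the known bound of $O(\log L/L)$, and shows that the factor $\log\log L$ is inherent. For the special cases of NRM and partition matroids, our results determine the optimal guarantee up to $O(\log\log L)$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A seller who allocates scarce items to customers one at a time must commit before knowing who comes next. In Network Revenue Management (NRM), each customer requests a product made of several items, and the seller accepts or declines. In Online Combinatorial Auctions (OCA), each customer has a valuation over bundles, and the seller also chooses which bundle to hand over. In both problems the customers are drawn independently from known distributions.

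Guarantees are usually stated in terms of $L$, the number of items that one customer can use. A policy can always earn a $1/(1+L)$ fraction of the fluid LP \citep{mrst,mmz}, and \citet{mmz} use finite affine planes to show that this is best possible when $L$ is a prime power.

The fluid LP, however, stands in for a quantity of more direct interest: the expected value of the best allocation in hindsight, or the value of the \emph{prophet}. On the affine plane input, the prophet earns at most twice as much as an online policy. Nearly all of the loss there is integrality gap, so that input says little about the cost of deciding online. Finding this cost has been open since \citet{kw}, and was raised again by \citet{ccfpw} and \citet{svw}. Recently, \citet{fpt} proved that no policy can guarantee more than $O(\log L/L)$ of the prophet's value. We know of no published guarantee of larger order than $1/L$.

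In this paper we find the exact order for \emph{$L$-local} valuations, meaning that each realized valuation depends on at most $L$ items. These items may vary with the realization, and the valuation on them is an arbitrary monotone function. The answer is neither $1/L$ nor $\log L/L$, but lies strictly between them.

\subsection{Overview of Our Results and Contribution}

Our main result is Theorem~\ref{thm:main}. It says that the optimal guarantee against the prophet is
\[
\Theta\!\left(\frac{\log L}{L\,\log(2\min\{\Delta,\log L\})}\right),
\]
where $\Delta$ bounds the ratio between any two positive values. Thus the loss grows in proportion to the number of value scales, until there are about $\log\log L$ of them. After that it stops growing.

Table~\ref{tab:results} displays the two extreme cases. It also lists the consequences for single-minded valuations, which include NRM and the intersection of $L$ partition matroids.

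\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{l|c|c}
\hline
Valuations & Equal values & General values\\
\hline
$L$-local & $\Theta\big(\frac{\log L}{L}\big)$ [\S\ref{sec:equal}, \S\ref{sec:hard}] & $\Theta\big(\frac{\log L}{L\log\log L}\big)$ [\S\ref{sec:general}, \S\ref{sec:hard}]\\
\hline
Single-minded: guarantee & $\Omega\big(\frac{\log L}{L}\big)$ [\S\ref{sec:equal}] & $\Omega\big(\frac{\log L}{L\log\log L}\big)$ [\S\ref{sec:general}]\\
Single-minded: impossibility & $e^{O(\sqrt{\log L})}/L$ & $O\big(\frac{\log L}{L}\big)$\\
\hline
\end{tabular}
\caption{Fraction of the prophet's value attainable online. The last row is due to \citet{fpt}.}
\label{tab:results}
\end{table}

\subsection{Discussion of Results}

\paragraph{Gaining a factor of $\log L$.}
No analysis based on the fluid LP can succeed, so we compare the prophet directly with the online dynamic program. Suppose all values equal $1$ and the online value $V$ is small. Then every feasible allocation consists of a \emph{fingerprint} of size $O(V)$, together with requests from a set of small total probability that the fingerprint determines. A union bound would show that the prophet does poorly too, except that there can be far too many fingerprints. We control them by splitting the inventory at random. Either many parts of the inventory support good online policies of their own, which contradicts $V$ being small, or the fingerprints that matter have total probability $e^{O(LV)}$.

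\paragraph{Losing a factor of $\log\log L$.}
We next combine policies for different value scales. This costs only a constant factor if the scales are a factor $\log L$ apart, so we keep one scale in every $\log\log L$. Discarding the others looks wasteful, but our impossibility result shows that the loss cannot be avoided. In our construction, choosing a bundle for a low-value agent amounts to guessing part of the type of certain later agents. A constant fraction of any one scale is enough to shut out the agents above it. The difficulty is to fit $\log\log L$ such scales into the number of items that a single scale already needs.

\paragraph{Scope.}
Our hard input gives each agent a choice among bundles, so for single-minded valuations a gap of $\log\log L$ remains. In the other direction, locality cannot be weakened to a bound on bundle size alone (Proposition~\ref{prop:rs}). As is usual in NRM, our policy knows the arrival order. It is not computationally efficient, and no policy with an $\omega(1/L)$ guarantee can be unless $\mathsf{NP}\subseteq\mathsf{BPP}$, because deterministic inputs include $L$-set packing \citep{lst}. We have not optimized constants.

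\subsection{Paper Outline}
Section~\ref{sec:model} defines the model and states the main theorem. Section~\ref{sec:equal} proves the guarantee for equal values, and Section~\ref{sec:general} extends it to general values. Section~\ref{sec:hard} proves the matching impossibility result. Section~\ref{sec:conclusion} lists open questions, and the appendices contain the remaining proofs.

\subsection{Further Related Work}

\paragraph{Guarantees of order $1/L$.}
\citet{kw} prove a guarantee of $1/(4L-2)$ for the intersection of $L$ matroids, which \citet{mnv} improve to $1/(1+L)$. \citet{ccfpw} attain $1/(1+L)$ for OCA with item prices. Before \citet{fpt}, the best impossibility results for partition matroids were $O(L^{-1/2})$ \citep{kw} and $L^{-1/2-\Omega(1/\log\log L)}$ \citep{svw}. For valuations over several bundles of size $L$, the bound $O(\log L/L)$ is due to \citet{msv}.

\paragraph{Downward-closed constraints.}
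For an arbitrary downward-closed family on $n$ elements, \citet{rub} gives guarantees that are inverse polylogarithmic in $n$. \citet{rs} nearly match them, using layered inputs in which small values arrive first. \citet{zhang} finds the tight order by combining such layers with the groups of \citet{bik}. Our hard input follows the same small-values-first principle. Zhang's positive result for binary values compares the prophet with the dynamic program, splitting into cases according to whether an acceptance gains more than $1/2$. Lemma~\ref{lem:finger} uses the same split, in the language of hypergraph containers \citep{bms,st}. All of these bounds depend on $n$, whereas ours do not depend on the size of the input.

\paragraph{Set systems and contention resolution.}
Separating small disjoint sets at random is a standard way to prove set-pair inequalities in the style of \citet{bol}. The weighted sums over points in convex position in Lemma~\ref{lem:lock} are a planar form of a construction of \citet{fpt}. They use it to build qualitatively independent partitions, a topic studied earlier by \citet{gkv} and \citet{aa}. Lemma~\ref{lem:load} uses the duality argument familiar from contention resolution \citep{cvz,ls}. Implementing a random feasible set through its conditional probabilities is in the spirit of \citet{ann}.

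\section{OCA with $L$-local Valuations}\label{sec:model}

\begin{definition}[$L$-local OCA]\label{def:oca}
There is a finite set $M$ of items, and item $i$ has $k_i\ge1$ identical \emph{units}. Agents $t=1,\dots,T$ arrive in this order. Agent $t$ has type $j\in N_t$ with probability $\lambda_j$, independently of the others, where the sets $N_t$ are finite and disjoint. Type $j$ has a monotone valuation $v_j:2^M\to\mathbb{R}_{\ge0}$ with $v_j(\emptyset)=0$. There is a set $A_j\subseteq M$ with $|A_j|\le L$ such that $v_j(A)=v_j(A\cap A_j)$ for all $A$.

An online policy knows all of this. When an agent arrives, the policy sees her type and irrevocably gives her a bundle, which uses up one unit of each of its items.
\end{definition}

Let $\ON$ be the largest expected welfare of an online policy, and let $\OPT$ be the expected welfare of the best allocation in hindsight. The \emph{spread} of an input is the ratio of its largest value to its smallest positive value. For $\Delta\in[1,\infty]$, let $\alpha(L,\Delta)$ be the infimum of $\ON/\OPT$ over $L$-local inputs with $\OPT>0$ and spread at most $\Delta$. Logarithms are natural unless a base is shown.

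\begin{theorem}[implied by Theorems~\ref{thm:general} and~\ref{thm:hard}]\label{thm:main}
For all sufficiently large $L$ and all $\Delta\in[1,\infty]$,
\[
\alpha(L,\Delta)=\Theta\!\left(\frac{\log L}{L\,\log(2\min\{\Delta,\log L\})}\right),
\]
where the implied constants are absolute.
\end{theorem}

A type is \emph{single-minded} if it has one value for bundles containing $A_j$, and value $0$ otherwise. Discrete-time NRM is the case where all types are single-minded. (Opening products before seeing the request is no restriction, since a policy can decide in advance how to treat each type.) The intersection of $L$ partition matroids is the further special case with one agent per element and one item per block.

\begin{corollary}\label{cor:nrm}
For discrete-time NRM with $L$-bounded products and arbitrary inventories, and for the intersection of $L$ partition matroids with finitely supported values,
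$\ON\ge\Omega\big(\frac{\log L}{L\log\log L}\big)\OPT$. If the spread is bounded by a constant, then $\ON\ge\Omega\big(\frac{\log L}{L}\big)\OPT$.
\end{corollary}

\noindent\textbf{Notation and terminology.}
For the positive results, give each agent a private dummy item with one unit. An \emph{option} is a pair $(j,A)$ with $A\subseteq A_j$ and $v_j(A)>0$. It uses the items of $A$ and the dummy item of its agent. Set
\[
\ell:=L+1,\qquad \theta:=\ell^{-1/2},\qquad \beta:=\frac{\log \ell}{1100\,\ell},
\]
and assume $\ell\ge256$. Each option uses at most $\ell$ items, and each type has at most $2^L$ options. These are the only consequences of locality that we need.

A set of options is \emph{feasible} if it respects all inventories. It then has at most one option per agent. It is \emph{realized} if all of its types arrive. For a feasible set $S$, let $\pi(S):=\prod_{(j,A)\in S}\lambda_j$ be the probability that $S$ is realized. For a set of types $\cC$, let $\lambda(\cC):=\sum_{j\in\cC}\lambda_j$. In the \emph{thinned input}, agent $t$ has type $j\in N_t$ with probability $\theta\lambda_j$, and is absent otherwise.

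\section{$\Omega(\log L/L)$ for Equal Values}\label{sec:equal}

In this section we fix a set $\cO$ of options, allow only these to be allocated, and count each of them as having value $1$. We show that a policy can compete with the prophet even if the policy faces the thinned input and the prophet does not. Section~\ref{sec:general} will use this slack.

\begin{theorem}\label{thm:equal}
Let $\nu$ be the largest size of a realized feasible subset of $\cO$ in the original input. Let $V$ be the largest expected number of options from $\cO$ that an online policy allocates in the thinned input. Then $V\ge\beta\,\bE[\nu]$.
\end{theorem}

Let $\cU$ be the set of all units. For $W\subseteq\cU$, consider the thinned input in which only the units of $W$ are available. Let $V(W)$ be its optimal online value, so that $V(\cU)=V$. We say that a set of options \emph{fits} in $W$ if it is feasible for these inventories. If $W^1,\dots,W^s$ are disjoint, then
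\begin{equation}\label{eq:super}
V(W^1)+\dots+V(W^s)\le V.
\end{equation}
Indeed, the $s$ optimal policies can be run side by side. The dummy items ensure that no two of them serve the same agent.

The proof has three steps.
\begin{enumerate}
\item[(i)] \textbf{Find fingerprints.} A set that fits in $W$ is largely described by $2V(W)$ of its options.
\item[(ii)] \textbf{Split the inventory.} By \eqref{eq:super}, deleting $O(V)$ options from any feasible set leaves a set whose possible fingerprints have total probability $e^{O(\ell V)}$.
\item[(iii)] \textbf{Take a union bound.} Each of the prophet's other options costs a factor $\ell^{-\Omega(1)}$ in probability, so there are only $O(\ell V/\log\ell)$ of them.
\end{enumerate}

\subsection{Fingerprints from the Dynamic Program}

\begin{lemma}\label{lem:finger}
Fix $W\subseteq\cU$. To every $F\subseteq\cO$ that fits in $W$ one can assign a set of types $\cC(W,F)$, with $\lambda(\cC(W,F))\le2V(W)/\theta$, so that the following holds. Every $S\subseteq\cO$ that fits in $W$ has a subset $F$ with $|F|\le2V(W)$ such that all types of $S\setminus F$ lie in $\cC(W,F)$.
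\end{lemma}

\begin{proof}
Let $V_t(b)$ be the optimal value from agents $t,\dots,T$ of the thinned input with inventory vector $b$. It is nonnegative and nondecreasing in $b$. If an option $o\in\cO$ of agent $t$ fits in $b$, define its \emph{gain} at $b$ to be $1+V_{t+1}(b-o)-V_{t+1}(b)$, where $b-o$ is the inventory left after allocating $o$. Let $\cC_t(b)$ be the set of types in $N_t$ that have an option of gain at least $1/2$. Allocating such an option whenever possible shows that
\begin{equation}\label{eq:bellman}
V_t(b)-V_{t+1}(b)\ge\tfrac{\theta}{2}\,\lambda(\cC_t(b)).
\end{equation}

Given $F$, let $b_t$ be the inventory of $W$ left after allocating the options of $F$ that belong to agents before $t$. Set $\cC(W,F):=\bigcup_t\cC_t(b_t)$. The sequence $V_t(b_t)$ starts at $V(W)$ and stays nonnegative. By \eqref{eq:bellman} and monotonicity, it falls by at least $\frac\theta2\lambda(\cC_t(b_t))$ at step $t$. This proves the bound on $\lambda(\cC(W,F))$.

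Given $S$, build $F$ by scanning the agents in order. If $S$ has an option $o$ for agent $t$, then $o$ fits in $b_t$, because $F\subseteq S$. Add $o$ to $F$ if its gain at $b_t$ is less than $1/2$. Otherwise its type lies in $\cC_t(b_t)$. Each addition makes $V_t(b_t)$ fall by more than $1/2$, so $|F|\le2V(W)$.
\end{proof}

If $V<1/2$, then the lemma with $W=\cU$ always gives $F=\emptyset$. Hence $\bE[\nu]\le\lambda(\cC(\cU,\emptyset))\le2\sqrt\ell\,V$, and Theorem~\ref{thm:equal} holds. From now on we assume $V\ge1/2$ and set
\[
K:=\lfloor8V\rfloor+1,\qquad\text{so that}\qquad 8V<K\le10V.
\]

\subsection{Splitting the Inventory}

A \emph{placement} of a feasible set $S$ is a set of units containing exactly as many units of each item as $S$ uses. It has at most $\ell|S|$ units. For $1\le g\le K$, let $W_g$ be a random subset of $\cU$ containing each unit independently with probability $\rho_g:=g/(4K)$.

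\begin{definition}[Rich and Lean Sets]
A feasible set $S\subseteq\cO$ of size $g$, where $1\le g\le K$, is \emph{rich} if a placement $P$ of $S$ satisfies
\[
\bP\big(V(W_g\cup P)<g/4\big)\le\tfrac12e^{-g\ell}.
\]
The choice of $P$ does not matter, since units of the same item are interchangeable. A feasible subset of $\cO$ is \emph{lean} if none of its subsets, including itself, is rich.
\end{definition}

\begin{lemma}\label{lem:rich}
Every feasible subset of $\cO$ can be made lean by deleting fewer than $K$ options.
\end{lemma}

\begin{proof}
Delete a maximal collection of disjoint rich subsets. What remains is lean. Suppose that at least $K$ options were deleted. Then some of the deleted sets $S_1,\dots,S_s$ have sizes $g_1,\dots,g_s$ with $K\le\sum_ag_a<2K$. Their union is feasible, so they have disjoint placements $P_1,\dots,P_s$, with at most $2K\ell$ units in total.

Build disjoint sets $W^1,\dots,W^s$ by putting $P_a$ in $W^a$, and independently sending every other unit to $W^a$ with probability $\rho_{g_a}$. This is possible because $\sum_a\rho_{g_a}\le1/2$. Then $W^a$ is distributed as $W_{g_a}\cup P_a$, conditioned on $W_{g_a}$ avoiding the other placements. That event has probability at least
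\[
(1-\rho_{g_a})^{2K\ell}\ge e^{-4K\ell\rho_{g_a}}=e^{-g_a\ell}.
\]
Since $S_a$ is rich, $V(W^a)\ge g_a/4$ with probability at least $1/2$. Taking expectations in \eqref{eq:super} gives $V\ge\sum_ag_a/8\ge K/8$, a contradiction.
\end{proof}

A lean set of size $g\le K$ is fairly likely to fit in a random set $W_g$ with $V(W_g)<g/4$. When it does, it has a fingerprint of size less than $g/2$, and that fingerprint is again lean. Passing to $W_g$ costs a factor $O(K/g)^{g\ell}$. The logarithms of these costs are summable over $g=K,K/2,K/4,\dots$, which gives the following bound.

\begin{lemma}[proved in Appendix~\ref{app:count}]\label{lem:count}
The sum of $\pi(F)$ over all lean sets $F$ with $|F|\le K$ is at most $e^{12K\ell}$.
\end{lemma}

\subsection{Bounding the Prophet}

\begin{proof}[Proof of Theorem~\ref{thm:equal}]
Suppose that $\nu\ge n+2K$ for a positive integer $n$. By Lemma~\ref{lem:rich}, some lean set of size at least $n+K$ is realized. Apply Lemma~\ref{lem:finger} to it with $W=\cU$. We obtain a realized lean set $F$ with $|F|\le2V\le K$, and $n$ further agents whose types lie in $\cC(\cU,F)$. By independence, a union bound and Lemma~\ref{lem:count},
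\[
\bP(\nu\ge n+2K)\le e^{12K\ell}\,\frac{(2V/\theta)^n}{n!}\le e^{12K\ell}\left(\frac{K\sqrt\ell}{n}\right)^{n},
\]
where we used $n!\ge(n/e)^n$ and $2eV\le K$.

Let $n_0:=100K\ell/\log\ell$. For $n\ge n_0$ we have $e^{12K\ell}\le\ell^{n/8}$ and $K\sqrt\ell/n\le\ell^{-1/4}$. The probability above is then at most $\ell^{-n/8}\le2^{-n}$. Since $K\le10V$ and $1\le2V$,
\[
\bE[\nu]\le2K+n_0+1\le22V+\frac{1000\,\ell}{\log\ell}\,V\le\frac{V}{\beta}.\qedhere
\]
\end{proof}

\section{$\Omega(\log L/(L\log\log L))$ for General Values}\label{sec:general}

\begin{theorem}\label{thm:general}
Let $G:=\lceil\log_2\log\ell\rceil$ and $G':=\min\{G,\,2+\log_2\Delta\}$. Every $L$-local input of spread at most $\Delta$ satisfies $\ON\ge\frac{\beta}{96\,G'}\,\OPT$.
\end{theorem}

We first construct a random feasible set $Y$ of large value by simulation, without looking at the real agents. We then show that a constant fraction of its value can be collected online.

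\subsection{Merging the Value Classes}

For $h\in\mathbb Z$, \emph{class $h$} consists of the options with value in $[2^h,2^{h+1})$. Fix an optimal hindsight allocation for every realization, and view it as a feasible set of options. Let $n_h$ be its expected number of options in class $h$, and let $x_i^h$ be the expected number of units of item $i$ that these options use. Then $\sum_hx_i^h\le k_i$.

\begin{lemma}[proved in Appendix~\ref{app:load}]\label{lem:load}
For each $h$, there is an online policy for the thinned input whose allocation $S^h$ lies in class $h$, has $\bE|S^h|\ge\beta n_h/2$, and uses at most $\beta x_i^h$ units of each item $i$ in expectation.
\end{lemma}

The nonempty classes occupy at most $G'$ residues modulo $G$. We can therefore choose a set $H$ of classes, all with the same residue, such that $\sum_{h\in H}2^hn_h\ge\OPT/(2G')$.

\begin{definition}[The Set $Y$]\label{def:Y}
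Do the following independently for each $h\in H$.
\begin{enumerate}
\item Simulate the policy of Lemma~\ref{lem:load} to obtain $S^h$.
\item Order the units of each item uniformly at random, and hand them out in this order to the options of $S^h$ as they are allocated. We regard these units as part of $S^h$.
\item Toss a fair coin for each agent.
\end{enumerate}
Two options \emph{clash} if they were handed a common unit. Let $Y^h$ consist of the options of $S^h$ whose agent's class-$h$ coin shows heads, and that clash with no option of any $S^{h'}$ with $h'>h$. Let $Y:=\bigcup_{h\in H}Y^h$.
\end{definition}

No two options of $Y$ clash, so $Y$ is feasible. Put
\[
\Phi:=\sum_{h\in H}2^h\,\bE|S^h|\ \ge\ \frac{\beta}{4G'}\,\OPT.
\]
A given unit of item $i$ is used by $S^{h'}$ with probability at most $\beta x_i^{h'}/k_i$, and these probabilities sum over $h'$ to at most $\beta$. The set $S^h$ holds at most $\ell|S^h|$ units and is independent of the other classes. Hence
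\begin{equation}\label{eq:clash}
\bE\Big[\text{number of options in }\textstyle\bigcup_{h'<h}S^{h'}\text{ that clash with }S^h\Big]\le\beta\ell\,\bE|S^h|.
\end{equation}
Every lower class in $H$ has $2^{h'}\le2^{h-G}$, and $\beta\ell\,2^{-G}\le1/2$. Accounting for clashes and coins,
\begin{equation}\label{eq:Yvalue}
\sum_{h\in H}2^h\,\bE|Y^h|\ \ge\ \tfrac12\big(1-\beta\ell\,2^{-G}\big)\Phi\ \ge\ \Phi/4.
\end{equation}

\subsection{Implementing $Y$ Online}

Let $Y_{<t}$ be the set of options of $Y$ that belong to agents before $t$. For an option $o$ of agent $t$, let $y(o):=\bP(o\in Y\mid Y_{<t})$. For $j\in N_t$, let $y_j^h$ be the sum of $y(o)$ over the options of type $j$ in class $h$. To reproduce $Y$ online we would need $\sum_hy_j^h\le\lambda_j$.

Each $S^h$ on its own meets this requirement with a factor $\sqrt\ell$ to spare. In $Y$, however, early options of low value are deleted because of later options of high value, and this leaks information about the future. The coins limit the leak to one bit per deletion. By \eqref{eq:clash}, that is a small multiple of $\log\ell$ per option, which the spare factor can absorb.

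\begin{lemma}[proved in Appendix~\ref{app:leak}]\label{lem:leak}
For each $h\in H$, we have $\bE\sum_j(y_j^h-\lambda_j)^+\le\bE|S^h|/8$.
\end{lemma}

\begin{definition}[The Policy]\label{def:policy}
The policy maintains a set $Y$, initially empty. At time $t$ it computes the numbers $y(o)$ from $Y_{<t}$. For each $j\in N_t$, it runs through $H$ in decreasing order and sets
\[
z_j^h:=\min\Big\{y_j^h,\ \lambda_j-\sum_{h'>h}z_j^{h'}\Big\}.
\]
For $o$ of type $j$ and class $h$, it sets $z(o):=y(o)\,z_j^h/y_j^h$, where $0/0:=0$.

If type $j$ arrives, the policy picks each option $o$ of type $j$ with probability $z(o)/\lambda_j$, allocates it, and adds it to $Y$. If nothing is allocated, it picks each option $o$ of agent $t$ with probability $(y(o)-z(o))/(1-\sum_{o'}z(o'))$, where $o'$ ranges over the options of agent $t$. It adds this option to $Y$ without allocating it. At most one option is picked in total.
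\end{definition}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The probabilities in Definition~\ref{def:policy} are valid because $\sum_hz_j^h\le\lambda_j$, and because the numbers $y(o)$ of one agent sum to at most $1$. Given the past, option $o$ is allocated with probability $z(o)$ and joins $Y$ with probability $y(o)$. So the policy's set $Y$ has the distribution of Definition~\ref{def:Y}. The allocated options form a subset of $Y$, and are therefore feasible.

We claim that $\sum_h2^hz_j^h\ge\frac13\sum_h2^h\min\{y_j^h,\lambda_j\}$ for each $j$. This is clear if $z_j^h=y_j^h$ for all $h$. Otherwise, let $h^*$ be the largest class with $z_j^{h^*}<y_j^{h^*}$. Then $\sum_{h\ge h^*}z_j^h=\lambda_j$, so the left side is at least $2^{h^*}\lambda_j$. The shortfall comes only from classes $h\le h^*$, and is at most $\sum_{h\le h^*}2^h\lambda_j\le2\cdot2^{h^*}\lambda_j$. This proves the claim.

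Finally, $\bE\sum_jy_j^h=\bE|Y^h|$. By \eqref{eq:Yvalue} and Lemma~\ref{lem:leak}, the policy earns at least
\[
\frac13\sum_{h\in H}2^h\,\bE\sum_j\min\{y_j^h,\lambda_j\}\ \ge\ \frac13\Big(\frac\Phi4-\frac\Phi8\Big)\ \ge\ \frac{\beta}{96\,G'}\,\OPT.\qedhere
\]
\end{proof}

\section{Upper Bound of $O(\log L/(L\log\log L))$}\label{sec:hard}

We now show that Theorem~\ref{thm:general} is tight for every spread. We begin with equal values, where the idea is easiest to see.

Take two items named $0$ and $1$. An \emph{owner} has a random bit $\sigma$ and needs item $\sigma$. An earlier \emph{guesser} needs either one of the two items. Serving the guesser forces the policy to guess $\sigma$, and a wrong guess locks the owner out. Now take $m$ agents with $n$ random bits each, and let every agent be a guesser for every bit of every other agent, on separate items. The valuations are $O(mn)$-local, and the prophet serves everyone. Once a policy has served one agent, it can serve each later agent with probability only $2^{-n}$. Choosing $n\approx\log_2m$ gives the bound $O(\log L/L)$.

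To go further, we place such groups on a binary tree of height $D$. The descendants of a node at each depth jointly guess the bits of that node's agents. The guessers' work shrinks geometrically with the depth. An owner, however, now faces $D$ times as many guesses, which would cancel the gain. We avoid this by letting several guessers test against the same items of the owner.

\begin{lemma}[proved in Appendix~\ref{app:lock}]\label{lem:lock}
Let $g\ge1$ and $s\ge g^3$ be integers. There is a set of at most $8s(g^2+1)$ items, with subsets $Q_0(\sigma),Q_1(\sigma),\dots,Q_g(\sigma)$ for each $\sigma\in\{0,1\}^s$, such that:
\begin{enumerate}
\item[(i)] $|Q_0(\sigma)|\le8s$;
\item[(ii)] $Q_0(\sigma),Q_1(\sigma),\dots,Q_g(\sigma)$ are pairwise disjoint;
\item[(iii)] $Q_0(\sigma)\cap Q_r(\sigma')\ne\emptyset$ whenever $1\le r\le g$ and $\sigma'\ne\sigma$.
\end{enumerate}
\end{lemma}

We call this structure a \emph{$(g,s)$-lock}. It accommodates $g$ guessers, while the owner's cost in (i) does not depend on $g$.

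\begin{definition}[Tree Configuration]\label{def:tree}
Let $n$ be the least power of two with $n\ge2\log_2L$, and set
\[
D:=\big\lfloor\min\{\log_2\Delta,\tfrac12\log_2n\}\big\rfloor,\qquad m:=\lfloor L/(2500\,n)\rfloor.
\]
Take a complete binary tree of height $D$, in which each node counts as its own descendant and its own ancestor. A node $u$ of height $h(u)$ has $2^{h(u)}$ leaves below it.

\emph{Agents.} Each node holds $m$ agents, and agents arrive in nondecreasing order of height. The type of an agent $t$ at node $u$ is a uniformly random string $\sigma_t\in\{0,1\}^n$, whose positions are divided evenly among the leaves below $u$. For a descendant $v$ of $u$ at distance $d$, let $\sigma_t[v]$ be the substring of length $n/2^d$ that belongs to the leaves below $v$.

\emph{Items.} For each such $t$ and $v$, divide the agents at $v$ other than $t$ into at most $\lceil m/(d+1)^2\rceil$ groups of size at most $(d+1)^2$. For each group, create a $((d+1)^2,\,n/2^d)$-lock on new items, with one unit each. Agent $t$ is its owner, and the members of the group are its guessers, numbered $r=1,2,\dots$.

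\emph{Valuations.} Agent $t$ at $u$ has value $2^{h(u)}$ for a bundle that contains the set $Q_0(\sigma_t[v])$ in every lock she owns, and some set of the form $Q_r(\sigma')$ in every lock where she is guesser $r$. She has value $0$ for all other bundles.
\end{definition}

For large $L$ we have $n/2^D\ge\sqrt n\ge(D+1)^6$, so all of these locks exist. We also have $m\ge2(D+1)^2$ and $m(D+1)\le L$.

\begin{theorem}\label{thm:hard}
For all sufficiently large $L$ and all $\Delta\in[1,\infty]$, the input of Definition~\ref{def:tree} is $L$-local, has spread at most $\Delta$, and satisfies
\[
\frac{\ON}{\OPT}\le\frac{3}{m(D+1)}=O\!\left(\frac{\log L}{L\,\log(2\min\{\Delta,\log L\})}\right).
\]
\end{theorem}

\begin{proof}
The spread is $2^D\le\Delta$. A realized valuation depends only on the sets $Q_0(\sigma_t[v])$ in the locks that the agent owns, and on the items of the locks where she guesses. The former contain at most
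\[
\sum_{d=0}^D2^d\cdot\frac{2m}{(d+1)^2}\cdot\frac{8n}{2^d}\le27\,mn
\]
items. For each $d$, she guesses in at most $m$ locks owned at distance $d$, so the latter contain at most
\[
\sum_{d\ge0}m\cdot\frac{8n}{2^d}\big((d+1)^4+1\big)=8\,(300+2)\,mn=2416\,mn
\]
items. The total is at most $2500\,mn\le L$.

Say that an agent is \emph{served} if she receives positive value. The prophet makes every guess correctly, and serves all agents by Lemma~\ref{lem:lock}(ii). Each height contributes $m2^D$, so $\OPT=m(D+1)2^D$.

Now fix an online policy. Call a leaf \emph{covered} once an agent at one of its ancestors has been served. Consider the arrival of an agent $t$ at node $u$. All earlier agents have height at most $h(u)$. So each covered leaf below $u$ lies below a descendant $v$ of $u$ where some agent was served. That agent holds a set $Q_r(\sigma')$ in a lock owned by $t$. By Lemma~\ref{lem:lock}(iii), agent $t$ can be served only if $\sigma_t[v]=\sigma'$. We distinguish two cases.

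\emph{At least half of the leaves below $u$ are covered.} Then the past prescribes at least $n/2$ bits of $\sigma_t$. Since $\sigma_t$ is independent of the past, agent $t$ can be served with probability at most $2^{-n/2}\le1/L$. Agents served in this case contribute at most $\OPT/L$ in expectation.

\emph{Fewer than half are covered.} Then serving $t$ earns $2^{h(u)}$ and covers more than $2^{h(u)}/2$ new leaves. There are $2^D$ leaves in all, so agents served in this case contribute at most $2\cdot2^D$.

Thus $\ON/\OPT\le1/L+2/(m(D+1))\le3/(m(D+1))$. The final estimate follows from $m=\Omega(L/\log L)$ and $D+1=\Omega(\log(2\min\{\Delta,\log L\}))$.
\end{proof}

The same guessing game explains why Theorem~\ref{thm:general} needs more than a bound on bundle size. If a guesser may choose among many more bundles, then Ruzsa--Szemer\'edi graphs give cheaper locks.

\begin{proposition}[proved in Appendix~\ref{app:rs}]\label{prop:rs}
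For infinitely many $L$, there is an OCA input with values in $\{0,1\}$, in which every minimal bundle of value $1$ has at most $L$ items, such that $\ON/\OPT=O(\log\log L/L)$.
\end{proposition}

\section{Conclusion and Open Questions}\label{sec:conclusion}

For $L$-local valuations, deciding online costs a factor $\Theta(L\log\log L/\log L)$, and a factor $\Theta(L/\log L)$ when values are equal. The fluid LP therefore overstates this cost by an unbounded factor, also in the special case of NRM.

Three questions remain. First, is the factor $\log\log L$ necessary for single-minded valuations? Our locks rely on the seller choosing a bundle, and we do not know how to remove that choice. Second, does an $\omega(1/L)$ guarantee hold for the intersection of $L$ arbitrary matroids? Lemma~\ref{lem:finger} needs no matroid structure, but \eqref{eq:super} relies on dividing the inventory. Finally, does the factor $\log\log L$ persist when the agents arrive in random order?

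\appendix

\section{Additions to Section~\ref{sec:equal}}

\subsection{Proof of Lemma~\ref{lem:count}}\label{app:count}

Let $Z_g$ be the sum of $\pi(S)$ over lean sets of size $g$, so that $Z_0=1$. Let $Z_g(W)$ be the same sum restricted to sets that fit in $W$. For real $x\ge0$, let $Z_{\le x}:=\sum_{g\le x}Z_g$.

Fix $1\le g\le K$ and a lean set $S$ of size $g$, with placement $P$. We have $P\subseteq W_g$ with probability at least $\rho_g^{g\ell}$. Conditioned on this, $W_g$ is distributed as $W_g\cup P$. Since $S$ is not rich,
\[
\bP\big(S\text{ fits in }W_g\text{ and }V(W_g)<g/4\big)\ge\tfrac12(\rho_g/e)^{g\ell}.
\]
Multiplying by $\pi(S)$ and summing over $S$ gives
\begin{equation}\label{eq:avg}
Z_g\le2\left(\frac{4eK}{g}\right)^{g\ell}\max_{W:\,V(W)<g/4}Z_g(W).
\end{equation}

Fix $W$ with $V(W)<g/4$. By Lemma~\ref{lem:finger}, each set counted in $Z_g(W)$ consists of a lean set $F$ of some size $f<g/2$, and $g-f$ options with types in $\cC(W,F)$. We have $\lambda(\cC(W,F))\le g\sqrt\ell/2$, and each type has at most $2^L$ options. Therefore
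\[
Z_g(W)\le\sum_{f<g/2}Z_f\,\frac{(2^{L-1}\sqrt\ell\,g)^{g-f}}{(g-f)!}\le\big(2^{L-1}\sqrt\ell\,e\big)^gZ_{\le g/2}\le e^{g\ell}Z_{\le g/2},
\]
where the second inequality uses $g^a/a!\le e^g$. Together with \eqref{eq:avg}, this gives
\[
Z_g\le2\,(4e^2K/g)^{g\ell}\,Z_{\le g/2}.
\]

The function $g\mapsto(4e^2K/g)^g$ is increasing on $(0,K]$. Hence, for real $1\le x\le K$,
\[
Z_{\le x}\le3x\,(4e^2K/x)^{x\ell}\,Z_{\le x/2}\le(e^5K/x)^{x\ell}\,Z_{\le x/2},
\]
using $3x\le e^{x\ell}$ and $4e^3\le e^5$. Also $Z_{\le x}=1$ for $x<1$. Iterating from $x=K$,
\[
\log Z_{\le K}\le\sum_{a\ge0}\frac{K\ell}{2^a}\,(5+a\log2)=(10+2\log2)K\ell\le12K\ell.\tag*{\qedsymbol}
\]

\section{Additions to Section~\ref{sec:general}}

\subsection{Proof of Lemma~\ref{lem:load}}\label{app:load}

Consider the policies for the thinned input that allocate only options of class $h$. For such a policy, let $S$ be its allocation, and let $u_i$ be the expected number of units of item $i$ that it uses. There are finitely many deterministic policies, and one of them allocates nothing. By LP duality, the maximum of $\bE|S|$ over randomized policies with $u\le\beta x^h$ equals
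\[
\min_{p\ge0}\ \max_{\text{policies}}\ \big(\bE|S|-p\cdot u+\beta\,p\cdot x^h\big).
\]

Fix item prices $p\ge0$. Let $\cO$ be the set of options in class $h$ whose items have total price at most $1/2$. In expectation, the prophet's class-$h$ options have total price $p\cdot x^h$, so at most $2p\cdot x^h$ of them lie outside $\cO$. Thus $\bE[\nu]\ge n_h-2p\cdot x^h$. Theorem~\ref{thm:equal} gives a policy that allocates only from $\cO$ and has $\bE|S|\ge\beta(n_h-2p\cdot x^h)$. For this policy,
\[
\bE|S|-p\cdot u\ \ge\ \tfrac12\,\bE|S|\ \ge\ \beta n_h/2-\beta\,p\cdot x^h.
\]
So the minimum above is at least $\beta n_h/2$.\qed

\subsection{Proof of Lemma~\ref{lem:leak}}\label{app:leak}

Fix $h\in H$. Let $X$ record the sets $S^{h'}$ (with their units) and $Y^{h'}$ for all $h'\ne h$. We bound the mutual information $I(S^h;X)$ from above, and then from below.

\paragraph{Upper bound.}
Let $X'$ be the part of $X$ that omits $(Y^{h'})_{h'<h}$. Then $X'$ is independent of $S^h$. Let $R$ be the set of options in $\bigcup_{h'<h}S^{h'}$ that clash with no option of a higher class other than $h$. The set $R$ is determined by $X'$. Let $R'$ consist of the options of $R$ that do not clash with $S^h$ either.

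Given $X'$ and $S^h$, the set $\bigcup_{h'<h}Y^{h'}$ is a uniformly random subset of $R'$. Its relative entropy with respect to a uniformly random subset of $R$ is $|R\setminus R'|\log2$. Conditional mutual information is at most the expected relative entropy with respect to any reference distribution that depends only on $X'$. By \eqref{eq:clash},
\begin{equation}\label{eq:infoup}
I(S^h;X)=I\big(S^h;(Y^{h'})_{h'<h}\mid X'\big)\le\bE|R\setminus R'|\cdot\log2\le\beta\ell\,\bE|S^h|.
\end{equation}

\paragraph{Lower bound.}
Let $S^h_t$ be the option of $S^h$ for agent $t$, with its units, if there is one. Let $S^h_{<t}:=(S^h_1,\dots,S^h_{t-1})$. For $j\in N_t$, define
\[
a_j:=\bP(S^h_t\text{ has type }j\mid S^h_{<t},X),\qquad b_j:=\bP(S^h_t\text{ has type }j\mid S^h_{<t}).
\]
In the simulation, the type of agent $t$ is independent of $S^h_{<t}$, so $b_j\le\theta\lambda_j$.

By the chain rule, $I(S^h;X)=\sum_tI(S^h_t;X\mid S^h_{<t})$. Each term can only decrease if $S^h_t$ is replaced by its type. A relative entropy is a sum of nonnegative terms $a\log(a/b)-a+b$, one for each outcome, and we keep only the types with $a_j>\lambda_j$. For these, $a_j/b_j\ge\sqrt\ell$, and so $\log(a_j/b_j)-1\ge\frac14\log\ell$. Hence
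\[
I(S^h;X)\ge\frac{\log\ell}{4}\,\bE\sum_j(a_j-\lambda_j)^+.
\]
Combined with \eqref{eq:infoup}, this gives
\begin{equation}\label{eq:excess}
\bE\sum_j(a_j-\lambda_j)^+\le\frac{4\beta\ell}{\log\ell}\,\bE|S^h|\le\frac18\,\bE|S^h|.
\end{equation}

\paragraph{From $a_j$ to $y_j^h$.}
The set $Y_{<t}$ is determined by $X$, $S^h_{<t}$ and the coins of class $h$. Those coins are independent of $(S^h,X)$, because lower classes are deleted according to $S^h$ and not $Y^h$. Since $Y^h\subseteq S^h$, the tower property gives $y_j^h\le\bE[a_j\mid Y_{<t}]$ for $j\in N_t$. By Jensen's inequality, $\bE(y_j^h-\lambda_j)^+\le\bE(a_j-\lambda_j)^+$. The lemma now follows from \eqref{eq:excess}.\qed

\section{Additions to Section~\ref{sec:hard}}

\subsection{Proof of Lemma~\ref{lem:lock}}\label{app:lock}

We follow the convex position argument of \citet{fpt}, using points on a parabola. Let $a:=\lceil s/g^2\rceil$, so that $g\le a\le2s/g^2$. Identify the $s$ bit positions with a subset $\Gamma$ of the grid $[a]\times[g^2]$, and set $\sigma(c):=0$ for $c\notin\Gamma$. For $r\in[g]$ let $p_r:=(r,r^2)$, and let
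\[
B:=\{c-p_r:\ c\in\Gamma,\ r\in[g]\}.
\]
Then $|B|\le(a+g)\cdot2g^2\le8s$. For $z\in B$, define
\[
f_z(\sigma):=\sum_{r=1}^gr\,\sigma(z+p_r)\ \in\ \{0,1,\dots,g^2\}.
\]
The items are the pairs in $B\times\{0,1,\dots,g^2\}$. Writing $\sigma^c$ for $\sigma$ with position $c$ flipped, set
\[
Q_0(\sigma):=\{(z,f_z(\sigma)):z\in B\},\qquad
Q_r(\sigma):=\{(c-p_r,\,f_{c-p_r}(\sigma^c)):c\in\Gamma\}.
\]

Property (i) and the bound on the number of items are immediate. For (ii), note that $Q_r(\sigma)$ has at most one item with first coordinate $z$. Its second coordinate differs from $f_z(\sigma)$ by exactly $r$ in absolute value. These items are distinct for $r=0,1,\dots,g$.

For (iii), fix $r\ge1$ and $\sigma'\ne\sigma$, and let $\varphi(c_1,c_2):=c_2-2rc_1$. Among the positions where $\sigma$ and $\sigma'$ differ, choose $c$ to maximize $\varphi$, and let $z:=c-p_r$. For $r'\ne r$,
\[
\varphi(z+p_{r'})=\varphi(c)+(r'-r)^2>\varphi(c),
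\]
so $\sigma$ and $\sigma'$ agree at $z+p_{r'}$. Hence $\sigma$ and $(\sigma')^c$ agree at all of $z+p_1,\dots,z+p_g$. The item $(z,f_z(\sigma))$ therefore lies in both $Q_0(\sigma)$ and $Q_r(\sigma')$.\qed

\subsection{Proof of Proposition~\ref{prop:rs}}\label{app:rs}

\citet{flnrrs} prove that there is a constant $c>0$ with the following property. For infinitely many $n$, some graph on $n$ vertices has an edge set that splits into $R\ge n^{c/\log\log n}$ induced matchings, each with $m\ge cn$ edges. Number the edges of each matching from $1$ to $m$. Let $J:=\lceil(\log\log n)/c\rceil$, so that $R^J\ge n$.

There are $m$ agents. Each agent owns $J$ copies of the vertex set, whose vertices are items with one unit. Her type is an independent and uniformly random matching for each of her copies. Agent $t$ has value $1$ for a bundle that contains
\begin{itemize}
\item in each of her own copies, all vertices not covered by her matching, and
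\item in each copy owned by another agent, both ends of the $t$-th edge of some matching.
\end{itemize}
She has value $0$ otherwise. A minimal such bundle has at most $Jn+2Jm\le2Jn=:L$ items.

The prophet serves all $m$ agents by using the realized matchings. Once an online policy has served one agent, that agent holds an edge in every copy of every later agent. The matchings are induced and edge-disjoint, so only the matching containing this edge covers both of its ends. Each later agent can therefore be served with probability at most $R^{-J}\le1/n$. Hence $\ON\le2$, while $\OPT=m=\Omega(L/\log\log L)$.\qed

\end{document}
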